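\documentclass{amsart}

\usepackage{amsmath, amsthm, amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\err}{\mathrm{err}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Local minima in the Gaussian core model]{Local minima and ground
  states in the high-dimensional Gaussian core model}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
  We study the energy landscape of the pair potential
  $e^{-\alpha\|x\|^2}$ in $\R^n$ for large $n$. For fixed density
  $\rho$ and fixed $\alpha < \pi^2/2$ we show that every lattice which
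  is a local minimum is a ground state among all point configurations,
  up to an exponentially small relative error. Its energy is
  asymptotic to $\rho(\pi/\alpha)^{n/2}$. The same holds for all local
  minima of any number of particles in a periodic box whose side
  length may be exponential in $n$. The ground state energy itself was
  previously known for $\alpha < 4\pi/e$. A threshold beyond $\pi^2/2$
  would improve the exponent in the upper bound for sphere packings.
\end{abstract}

\maketitle

\section{Introduction}

Let $X \subseteq \R^n$ be a closed discrete set and let $X_r$ be its
intersection with the ball $B_r$ of radius $r$ around the origin. We
say that $X$ has density $\rho$ if $|X_r|/\vol B_r \to \rho$. Its
energy for the Gaussian potential $f_\alpha(r) = e^{-\alpha r}$ is
\[
  \Ecal(f_\alpha,X) = \liminf_{r \to \infty} \frac{1}{|X_r|}
  \sum_{x,x' \in X_r,\ x \neq x'} e^{-\alpha\|x-x'\|^2}.
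\]
For a lattice $L$ this equals
$\sum_{x \in L \setminus \{0\}} e^{-\alpha\|x\|^2}$. This is the
Gaussian core model of Stillinger \cite{Stillinger}. By Siegel's mean
value theorem \cite{Siegel}, the average energy of the lattices of
density $\rho$ is
\[
  M = \rho\,(\pi/\alpha)^{n/2}.
\]

Exact minimizers are known only in a few dimensions. Cohn, Kumar,
Miller, Radchenko and Viazovska \cite{CKMRV} found them in dimensions
$8$ and $24$; see Luo and Wei \cite{LuoWei3, LuoWei4} for lattices in
dimensions $3$ and $4$. In high dimensions, Cohn and de Courcy-Ireland
\cite{CdCI} proved that the least possible energy is $(1+o(1))M$ when
$\alpha < 4\pi/e$, and that this is false when $\alpha > \pi e$.

Local minima are harder to survey. Sarnak and Str\"ombergsson \cite{SS}
and Coulangeon \cite{Coulangeon} treated lattices whose shells are
spherical $4$-designs. Heimendahl, Marafioti, Thiemeyer, Vallentin and
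Zimmermann \cite{HMTVZ} determined Morse indices of the even unimodular
lattices up to dimension $24$, and they found local maxima in dimension
$32$. These results concern particular lattices. They also show that
the landscape can be rugged: for large $\alpha$ the Niemeier lattices
with root systems $A_{24}$ and $D_{24}$ are local minima, although the
Leech lattice has much smaller energy.

The question behind this local analysis is how far a local minimum can
be from a global one. We answer it in high dimensions for
$\alpha < \pi^2/2$, without any assumption on the structure of the
local minimum.

\subsection{Structure of the paper and main results}

Fix $t$ with $1 < t < \pi/2$. There are constants $\kappa, c > 0$ and
$n_0$, depending only on $t$, such that the next three theorems hold
for all $n \geq n_0$ and all $\alpha, \rho > 0$, with
\[
  R = e^{-\kappa n}\bigl(M + t^{-n/2}\bigr).
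\]
They are proved in Section~\ref{sec:Results}.

\subsubsection{Ground states}

\begin{theorem}
  \label{thm:ground}
  Every configuration $X \subseteq \R^n$ of density $\rho$ satisfies
  $\Ecal(f_\alpha,X) \geq M - R$.
\end{theorem}

\subsubsection{Critical lattices}

We consider $\Ecal(f_\alpha,\cdot)$ as a function on the space of
lattices of density $\rho$.

\begin{theorem}
  \label{thm:lattices}
  Let $L \subseteq \R^n$ be a lattice of density $\rho$ with energy
  $E \geq M + R$. Then the Hessian of the energy at $L$ has trace at
  most $-cn(E-M)$. If $L$ is critical, then its Morse index is at least
  $cn(1 - M/E)$. In particular, every local minimum has energy less
  than $M+R$.
\end{theorem}

\subsubsection{Particles in a box}

For a lattice $\Lambda$ with shortest vector length
$\lambda_1(\Lambda)$ and dual lattice $\Lambda^*$, the energy of $N$
particles $x_1, \ldots, x_N$ on the torus $\R^n/\Lambda$ is
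\begin{equation}
  \label{eq:periodic}
  \frac{1}{N} \sum_{i,j=1}^N \sum_{v \in \Lambda}
  e^{-\alpha\|x_i - x_j + v\|^2} - 1,
\end{equation}
and their density is $\rho = N/\vol(\R^n/\Lambda)$.

\begin{theorem}
  \label{thm:particles}
  Suppose that $\alpha\lambda_1(\Lambda)^2 \geq n/2$ and
  $\pi^2\lambda_1(\Lambda^*)^2/\alpha \geq e^{-\kappa n}$. Then, for
  every $N$, the energy of every local minimum of~\eqref{eq:periodic}
  on $(\R^n/\Lambda)^N$ lies between $M-R$ and $M+R$.
\end{theorem}

The hypothesis holds for the cubic box $\Lambda = \ell\Z^n$ when
$n/2 \leq \alpha\ell^2 \leq e^{\kappa n}$.

\subsubsection{The threshold}

If $\alpha < \pi^2/2$ we may choose $t > \alpha/\pi$. Then
$t^{-n/2} \leq M$ for large $n$, and we obtain the following.

\begin{corollary}
  \label{cor:main}
  Fix $\rho > 0$ and $0 < \alpha < \pi^2/2$. As $n \to \infty$, the
  ground state energy at density $\rho$, the energy of every locally
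  minimal lattice, and the energy of every local minimum as in
  Theorem~\ref{thm:particles} are all equal to
  \[
    \bigl(1 + O(e^{-\kappa n})\bigr)\, \rho\,(\pi/\alpha)^{n/2}
  \]
  for some $\kappa = \kappa(\alpha) > 0$.
\end{corollary}

The range $\pi^2/2 \leq \alpha \leq \pi e$ remains open. In
Section~\ref{ssec:packings} we show that determining the ground state
energy to be $(1+o(1))M$ for any $\alpha > \pi^2/2$ would lower the
exponent in the sphere packing bound. We have not computed $\kappa$ or
$n_0$, and we do not know whether the bound on the size of the box is
necessary.

\subsubsection{Proof techniques}

We split the energy into $M$, a positive contribution of short
distances, a positive contribution of long wavelengths, and an
exponentially small error. Both positive contributions enter the trace
of the Hessian with a negative sign, so they are negligible at a local
minimum. Section~\ref{sec:Toolbox} collects the tools and
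Section~\ref{sec:Strategy} states the splitting. It comes from Cauchy's
formula for the theta function with a weight, in the manner of
Carleman's formula and of approximate functional equations. The weight
is constructed and analyzed in Section~\ref{sec:Weight}.

The trace of the Hessian was used by Regev and Stephens-Davidowitz
\cite{RSD} to exclude local maxima for large $\alpha$. Like the bound
in \cite{CdCI}, Theorem~\ref{thm:ground} uses only the positivity of
the pair correlation and of its Fourier transform. The constant
$\pi/2$ first appeared in the sphere packing problem. Afkhami-Jeddi,
Cohn, Hartman, de Laat and Tajdini \cite{ACHLT} conjectured that the
linear programming bound of Cohn and Elkies \cite{CE} is
$(e/(2\pi)+o(1))^{n/2}$. This was proved in \cite{OpenAI} by deforming
the Mellin transform of a Gaussian and reading off signs at real saddle
points. Our weight is a counterpart of that deformation in the
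temperature variable, and we take from there the idea of obtaining
positivity at real saddle points. Our proofs do not use the results of
\cite{OpenAI}.

\section{Toolbox}
\label{sec:Toolbox}

We put $k = n/2$ and keep $t \in (1,\pi/2)$ fixed. The letters
$c, C, \delta$ denote positive constants which depend only on $t$ and
may change from line to line. We assume that $k$ is large in terms of
$t$. Unless stated otherwise, $o(1)$ refers to $k \to \infty$, and all
estimates are uniform in the remaining variables. The unit mass at $y$
is written $[y]$.

\subsection{Poisson pairs}

A \emph{Poisson pair} consists of two nonnegative measures $\mu, \mu^*$
on $[0,\infty)$ for which
\[
  \Theta(\tau) = \int e^{-k\tau y}\, d\mu(y) \quad\text{and}\quad
  \Theta^*(\tau) = \int e^{-k\tau y}\, d\mu^*(y)
\]
converge for $\re\tau > 0$ and satisfy
\begin{equation}
  \label{eq:poisson}
  \Theta(\tau) = \tau^{-k}\,\Theta^*(1/\tau).
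\end{equation}
This condition is symmetric in $\mu$ and $\mu^*$. By Poisson summation,
particles $x_1, \ldots, x_N$ on $\R^n/\Lambda$ give the pair
\begin{equation}
  \label{eq:pair}
  \begin{split}
    \mu &= \frac{1}{N} \sum_{i,j} \sum_{v \in \Lambda}
    \left[\frac{\alpha\|x_i-x_j+v\|^2}{kt}\right], \\
    \mu^* &= t^k M \sum_{\xi \in \Lambda^*}
    \Bigl|\frac{1}{N}\sum_j e^{2\pi i \xi \cdot x_j}\Bigr|^2
    \left[\frac{\pi^2 t\|\xi\|^2}{k\alpha}\right].
  \end{split}
\end{equation}
A lattice is the case $N=1$. A finite set
$\{x_1, \ldots, x_N\} \subseteq \R^n$ also gives a Poisson pair. Here
we take only $v = 0$ in $\mu$, and $\mu^*$ is the image of
$(\pi t/\alpha)^k N^{-1} |\sum_j e^{2\pi i\xi\cdot x_j}|^2\, d\xi$
under $\xi \mapsto \pi^2t\|\xi\|^2/(k\alpha)$.

In these examples $\mu = [0] + \mu_0$ with $\mu_0 \geq 0$. For any
Poisson pair of this form we define
\begin{align*}
  E &= \int e^{-kty}\, d\mu_0, \\
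  D_1 &= \int (ty-1)\, e^{-kty}\, d\mu_0, \\
  D_2 &= \int ty\,(ty - 1 - 1/k)\, e^{-kty}\, d\mu_0.
\end{align*}
In the examples $E$ is the energy per particle.

\subsection{The trace of the Hessian}

Let $H$ be symmetric and traceless, and write $H[x] = x^{\sf T}Hx$. As
in \cite{HMTVZ}, the Hessian at a lattice $L$ is the quadratic term in
the expansion of $\Ecal(f_\alpha, e^{H/2}L)$, that is
\begin{equation}
  \label{eq:hessian}
  \nabla^2\Ecal(f_\alpha,L)[H] = \frac{1}{2} \sum_{x \in L}
  \bigl(\alpha^2 H[x]^2 - \alpha H^2[x]\bigr) e^{-\alpha\|x\|^2}.
\end{equation}
Traces and eigenvalues refer to the norm given by $\Tr H^2$.

\begin{lemma}
  \label{lem:trace}
  \begin{enumerate}
  \item[(a)] The Hessian at a lattice $L$ has trace
    $\frac{n-1}{2n}k^2D_2$. If $L$ is critical, then all its
    eigenvalues are at least $-(E+D_1)/4$.
  \item[(b)] If $\alpha\lambda_1(\Lambda)^2 \geq k$, then $D_1 \geq 0$
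    at every local minimum of~\eqref{eq:periodic}.
  \end{enumerate}
\end{lemma}

\begin{proof}
  (a) When $H$ runs through an orthonormal basis of the traceless
  symmetric matrices,
  \[
    \sum_H H[x]^2 = \frac{n-1}{n}\|x\|^4 \quad\text{and}\quad
    \sum_H H^2[x] = \frac{(n-1)(n+2)}{2n}\|x\|^2.
  \]
  This gives the trace. At a critical point the matrix
  $\sum_x \alpha xx^{\sf T}e^{-\alpha\|x\|^2}$ is a multiple of the
  identity, and its trace is $k(E+D_1)$. Now drop the terms $H[x]^2$
  in~\eqref{eq:hessian}.

  (b) We have
  $\Delta e^{-\alpha\|x\|^2} =
  4\alpha(\alpha\|x\|^2-k)e^{-\alpha\|x\|^2}$. So the terms with
  $i \neq j$ in $D_1$ add up to a positive multiple of the Laplacian
  of~\eqref{eq:periodic} in all particle coordinates, which is
  nonnegative at a local minimum. The terms with $i=j$ and $v \neq 0$
  are nonnegative by assumption.
\end{proof}

\section{Strategy}
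\label{sec:Strategy}

We represent $\Theta(t)$ by Cauchy's formula with a weight
$e^{kq(\tau)}$. On the right half of the contour we expand $\Theta$ in
terms of $\mu$, and on the left half in terms of $\mu^*$. For a
configuration without structure we expect $|\Theta(\tau)-1|$ to be at
most a multiple of $(\re\tau)^{-k}$. The weight must compensate for
this growth, so the relevant function is
\[
  \Phi(\tau) = \re q(\tau) - \log\re\tau.
\]

\begin{proposition}
  \label{prop:weight}
  There is a closed Jordan domain $\Omega$ in the open right
  half-plane, invariant under $\tau \mapsto \bar\tau$ and
  $\tau \mapsto 1/\tau$, with $\Omega \cap \R = [2/\pi,\pi/2]$. There
  are a point $\omega \in \Omega$ with $|\omega| = 1$ and
  $\im\omega > 0$, numbers $t < \tau_1 < \tau_3 < \pi/2$ and $c_0 > 0$,
  and a function $q$, holomorphic near $\Omega$ and real on the real
  axis, with the following properties. Put $\tau_0 = 1/\tau_1$.
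  \begin{enumerate}
  \item[(a)] $q(1/\tau) = q(\tau) - \log\tau$ and
    $q(\tau_0) = q'(\tau_0) = 0$. Moreover $q'' > 0$ on
    $[2/\pi,\pi/2]$.
  \item[(b)] For every $s \in [\tau_0,\tau_3]$ there is a path
    $\gamma_s$ in $\Omega$ from $\bar\omega$ to $\omega$, of length at
    most $C$. It contains the segment $\{s+iv : |v| \leq c_0\}$, and
    $|\im\tau| \geq c_0$ on the rest of it. All $\tau \in \gamma_s$
    satisfy
    \begin{equation}
      \label{eq:descent}
      \re\tau \leq s \quad\text{and}\quad
      \Phi(\tau) \leq \Phi(s) - c_0|\tau-s|^2.
    \end{equation}
  \end{enumerate}
\end{proposition}

Put $\zeta(s) = sq'(s)$. By (a), $\zeta(1/s) = 1-\zeta(s)$, and $\zeta$
increases from $0$ to $1$ on $[\tau_0,\tau_1]$. Also
\begin{equation}
  \label{eq:values}
  \Phi(\tau_1) = 0 \quad\text{and}\quad q(t) - \log t = q(1/t) > 0.
\end{equation}
For a function $K$ holomorphic near $\Omega$, for
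$\theta \in \{t,1/t\}$ and for $y \geq 0$ we define
\begin{align*}
  \varphi[K](y) &= \frac{1}{2\pi i} \int_{\gamma_{\tau_1}}
  e^{k(q(\tau)-\tau y)} K(\tau)\, d\tau, \\
  I_\theta[K](y) &= \frac{1}{2\pi i} \int_{\gamma_{\tau_1}}
  e^{k(q(\tau)-q(\theta)-\tau y)} K(\tau)\, \frac{d\tau}{\tau-\theta}.
\end{align*}
We allow $K$ to depend on $y$, and we use three pairs of functions:
\begin{align*}
  K_0 &= 1, & K_0^* &= 1, \\
  K_1 &= \tau y - 1, & K_1^* &= -\tau y, \\
  K_2 &= \tau y(\tau y-1-1/k) + \tau - t, &
  K_2^* &= \tau y(\tau y-1-1/k) + 1/\tau - t.
\end{align*}
The last two terms of $K_2$ cancel at $\tau = t$. Their purpose is to
make $K_2^*$ strictly negative in~\eqref{eq:tau2} below. The involution
$g(\tau) \mapsto \tau^{-k}g(1/\tau)$ turns the operator
$\tau\partial_\tau$ into $-\tau\partial_\tau - k$.
Hence~\eqref{eq:poisson} implies
\[
  F_j(\tau) := \int K_j(\tau,y)e^{-k\tau y}\, d\mu(y)
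  = \tau^{-k}\int K_j^*(1/\tau,y)e^{-ky/\tau}\, d\mu^*(y).
\]
Apply Cauchy's formula at $t$ to $F_j(\tau)e^{k(q(\tau)-q(t))}$, with
the contour formed by $\gamma_{\tau_1}$ and its image under
$\tau \mapsto 1/\tau$. Use the first expression for $F_j$ on
$\gamma_{\tau_1}$. On the other half use the second expression and
substitute $1/\tau$ for $\tau$. By Proposition~\ref{prop:weight}(a) the
result is the exact identity
\begin{equation}
  \label{eq:identity}
  F_j(t) = \int I_t[K_j]\, d\mu
  + t^{-k}\int I_{1/t}\bigl[K_j^*/(t\tau)\bigr]\, d\mu^*.
\end{equation}
We shall determine the signs of these kernels on an interval $[0,y_2]$
and show that the remaining parts of the integrals are negligible. This
yields our main technical result.

\begin{theorem}
  \label{thm:splitting}
  There are numbers $0 < y_0 < y_2$, depending only on $t$, and
  positive continuous functions $a, a^*$ on $[0,y_2]$, depending on $t$
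  and $k$, such that
  \begin{equation}
    \label{eq:small}
    a(y) = (1+O(e^{-\delta k}))e^{-kty}, \qquad
    a^*(y) = (1+O(e^{-\delta k}))e^{-ky/t}
  \end{equation}
  for $y \leq y_0$, and such that the following holds for every Poisson
  pair with $\mu = [0]+\mu_0$, $\mu_0 \geq 0$. Define measures on
  $[0,y_2]$ by $d\nu = a\,d\mu_0$ and $d\nu^* = t^{-k}a^*\,d\mu^*$, and
  put $\err = e^{-\delta k}(E+t^{-k})$. Then
  \begin{align}
    \label{eq:E}
    E &= \int d\nu + \int d\nu^* + O(\err), \\
    \label{eq:D1}
    D_1 &\leq -c\int d\nu - c\int y\, d\nu^* + C\,\err, \\
    \label{eq:D2}
    D_2 &\leq -c\int y\, d\nu - c\int y\, d\nu^* + C\,\err.
  \end{align}
\end{theorem}

\section{The weight and its kernels}
\label{sec:Weight}

\subsection{Proof of Proposition~\ref{prop:weight}}

\subsubsection{A conformal map}

On the strip $S = \{0 \leq \re\sigma \leq 1\}$ consider
\[
  T(\sigma) = \frac{\sigma}{1-\sigma}\cot\frac{\pi\sigma}{2}.
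\]
This function is holomorphic and has no zeros near $S$. It satisfies
$T(1-\sigma) = 1/T(\sigma)$, $T(0) = 2/\pi$ and $T(1) = \pi/2$. For
real $b$,
\begin{equation}
  \label{eq:right}
  T(1+ib) = (1+ib)\,\frac{\tanh(\pi b/2)}{b},
\end{equation}
and $x\coth x \leq 1+x^2/3$ gives
\begin{equation}
  \label{eq:left}
  \re T(ib) = \frac{b\coth(\pi b/2)}{1+b^2} \leq \frac{2}{\pi}.
\end{equation}
As $\im\sigma \to \infty$ we have
\begin{equation}
  \label{eq:top}
  T(\sigma) = i + \frac{i}{\sigma-1} + O(e^{-\pi\im\sigma}).
\end{equation}
The logarithmic derivative
\[
  \frac{T'(\sigma)}{T(\sigma)} = \frac{1}{\sigma} + \frac{1}{1-\sigma}
  - \frac{\pi}{\sin\pi\sigma}
\]
is $O(|\sigma|^{-2})$ at infinity and has real part $1/(1+b^2)$ at
$\sigma = ib$ and $\sigma = 1+ib$. By the minimum principle its real
part is positive on $S$. Since $S$ is convex, $\log T$ is injective on
$S$. Moreover $\arg T$ increases along each vertical line, from
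$-\pi/2$ to $\pi/2$, and vanishes on $[0,1]$. So $T$ is injective,
$\re T > 0$, and $\im T$ has the sign of $\im\sigma$.

Next, the function $\sigma/T(\sigma) = (1-\sigma)\tan(\pi\sigma/2)$ is
real on $[0,1]$ and on $\re\sigma = 1$. Its imaginary part is
$\tanh(\pi b/2)$ at $\sigma = ib$, and is $1-\re\sigma+o(1)$ as
$\im\sigma \to \infty$. By the minimum principle,
\begin{equation}
  \label{eq:pick}
  \im\bigl(\sigma/T(\sigma)\bigr) \geq 0
  \quad\text{for } \sigma \in S,\ \im\sigma \geq 0.
\end{equation}

\subsubsection{The function $q$}

Choose $\varepsilon > 0$ so small that
$\tau_1 = T(1-\varepsilon/(1+2\varepsilon))$ exceeds $t$, and choose
$\tau_3 \in (\tau_1,\pi/2)$. Define $q$ by $q(\tau_0) = 0$ and
\[
  \tau q'(\tau) = (1+2\varepsilon)\sigma - \varepsilon,
  \quad\text{where } \tau = T(\sigma).
\]
Then $q'(\tau_0) = 0$. Replacing $\sigma$ by $1-\sigma$ replaces
$\tau q'(\tau)$ by $1-\tau q'(\tau)$, which gives
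$q(1/\tau) = q(\tau)-\log\tau$. By~\eqref{eq:pick},
\begin{equation}
  \label{eq:imag}
  \im q'(\tau) \geq \varepsilon\,\im\tau/|\tau|^2
  \quad\text{for } \tau \in T(S),\ \im\tau \geq 0.
\end{equation}
In particular $q'' > 0$ on $[2/\pi,\pi/2]$. This proves (a).

\subsubsection{The paths}

On the curve~\eqref{eq:right} write $\tau = |\tau|e^{i\vartheta}$, so
that $b = \tan\vartheta$. Along this curve
\begin{align*}
  d\re q &= \re\bigl((1+\varepsilon+i(1+2\varepsilon)b)
  (d\log|\tau| + i\,d\vartheta)\bigr) \\
  &= (1+\varepsilon)\,d\log|\tau|
  + (1+2\varepsilon)\,d\log\cos\vartheta.
\end{align*}
Hence $d\Phi = \varepsilon\,d\log(\re\tau\,\cos\vartheta)$. As $b$ runs
from $0$ to $\infty$, both $\re\tau$ and $\cos\vartheta$ decrease to
$0$, so $\Phi$ decreases to $-\infty$.

On the horizontal segment $\im\sigma = B$ we have $\re T \sim 1/B$
by~\eqref{eq:top}, and $dq/d\sigma = O(1/B)$. Thus
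$\Phi \to -\infty$ uniformly on the image of this segment as
$B \to \infty$. Fix $B$ so large that on this image $\im\tau > 1/2$,
$\re\tau < 2/\pi$ and $\Phi < \min_{[\tau_0,\tau_3]}\Phi - 1$. Let
$\Omega$ be the image under $T$ of the rectangle
$\{\sigma \in S : |\im\sigma| \leq B\}$, and let $\omega = T(1/2+iB)$.

For $s \in [\tau_0,\tau_3]$, go vertically upwards from $s$ until the
boundary of $\Omega$ is reached. This vertical segment has length
bounded below, and by~\eqref{eq:left} and the choice of $B$ it ends on
the curve~\eqref{eq:right}. Follow that curve up to $T(1+iB)$, and then
follow the upper boundary to $\omega$. Together with its mirror image
this is $\gamma_s$. On the vertical segment~\eqref{eq:imag} gives
$\Phi(s+iv) \leq \Phi(s) - cv^2$. Along the curve~\eqref{eq:right},
$\Phi$ and $\re\tau$ decrease while $\im\tau$ increases. The upper
boundary is covered by the choice of $B$. This proves (b) for a
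sufficiently small $c_0$. \qed

\subsection{Saddle point estimates}

Let $h(x) = x-1-\log x \geq 0$. Choose $\tau_2 \in (\tau_1,\tau_3)$ so
close to $\tau_1$ that
\begin{equation}
  \label{eq:tau2}
  \begin{gathered}
    q'(\tau_2) < 1/t, \qquad h(\zeta(\tau_2)) < c_0^3/2, \\
    \zeta(s)(\zeta(s)-1) + 1/s - t < 0
    \quad\text{for } s \in [1/t,\tau_2].
  \end{gathered}
\end{equation}
This is possible because all these strict inequalities hold with
$\tau_1$ in place of $\tau_2$. Put $y_1 = q'(\tau_1) = 1/\tau_1$ and
$y_2 = q'(\tau_2)$. Every $y \in [0,y_2]$ equals $q'(s)$ for a unique
$s \in [\tau_0,\tau_2]$, and from now on $s$ and $y$ are related in
this way. The function $\psi(y) = q(s)-sy$ has derivative $-s$, and
$\psi(0) = 0$, $\psi(y_1) = -\log(ey_1)$. By strict convexity of $q$,
\begin{equation}
  \label{eq:legendre}
  \psi(y) \leq q(u) - uy \quad\text{for } u \in [\tau_0,\tau_2],
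\end{equation}
with equality only for $u = s$.

In the next lemma $K$ is holomorphic on a fixed neighborhood of
$\Omega$, real on the real axis, and bounded there by $C(1+y)^2$.

\begin{lemma}
  \label{lem:saddle}
  Let $\theta \in \{t,1/t\}$. For $y \in [0,y_2]$ the following hold.
  \begin{enumerate}
  \item[(a)] $\varphi[K](y) = (2\pi kq''(s))^{-1/2}\,
    e^{k\psi(y)}\,(K(s)+o(1))$.
  \item[(b)] If $|s-\theta| \geq \eta > 0$, then, with constants
    depending also on $\eta$,
    \[
      I_\theta[K](y) = e^{-k\theta y}
      \bigl(\mathbf{1}_{s<\theta}\,K(\theta) + O(e^{-\delta k})\bigr).
    \]
  \item[(c)] $I_\theta[1](y) > 0$ and
    $I_\theta[K](y) =
    \bigl(K(\max(s,\theta))+o(1)\bigr)\,I_\theta[1](y)$.
  \end{enumerate}
  Furthermore, there is a $\delta_0 > 0$ such that for $y > y_2$:
  \begin{enumerate}
  \item[(d)] $|\varphi[K](y)|$ and $e^{kq(\theta)}|I_\theta[K](y)|$ are
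    at most $(ey)^{-k}e^{-\delta_0ky}$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  For $y > 0$ we have the identity
  \begin{equation}
    \label{eq:phase}
    \re(q(\tau)-\tau y) = \Phi(\tau) - \log(ey) - h(y\re\tau).
  \end{equation}

  (a) Move the contour to $\gamma_s$. If $sy = \zeta(s) \leq 1$, then
  $h(y\re\tau) \geq h(sy)$ on $\gamma_s$, since $\re\tau \leq s$.
  Otherwise $h(sy) < c_0^3/2$. So by~\eqref{eq:descent}
  and~\eqref{eq:phase}, the quantity $\re(q(\tau)-\tau y)-\psi(y)$ is
  at most $-c_0v^2$ at $\tau = s+iv$ with $|v| \leq c_0$, and at most
  $-c_0^3/2$ on the rest of $\gamma_s$. These bounds extend to $y=0$ by
  continuity. The phase is stationary at $s$, so Laplace's method
  gives (a), uniformly in $s$.

  (b) Move the contour to $\gamma_s$ again. We pick up the residue at
  $\theta$ if $s < \theta$. The same use of Laplace's method gives
  \begin{equation}
    \label{eq:away}
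    I_\theta[K](y) = \mathbf{1}_{s<\theta}\,K(\theta)e^{-k\theta y}
    + e^{-kq(\theta)}\varphi[1](y)
    \Bigl(\frac{K(s)}{s-\theta}+o(1)\Bigr).
  \end{equation}
  Now use (a) and the strict inequality in~\eqref{eq:legendre} for
  $u = \theta$.

  (c) By~\eqref{eq:away}, $I_\theta[1](y_2) > 0$. The derivative of
  $e^{k\theta y}I_\theta[1](y)$ is
  $-ke^{k\theta y-kq(\theta)}\varphi[1](y)$. Therefore
  \begin{equation}
    \label{eq:ode}
    I_\theta[1](y) > ke^{-kq(\theta)}\int_y^{y_2}
    e^{k\theta(y'-y)}\varphi[1](y')\, dy' \geq 0.
  \end{equation}
  We claim that the ratio
  $r(y) = e^{-kq(\theta)}\varphi[1](y)/I_\theta[1](y)$ equals
  $\max(s-\theta,0)+o(1)$. Fix a small $\eta > 0$. For
  $|s-\theta| \geq \eta$ the claim follows from~\eqref{eq:away}. For
  $|s-\theta| < \eta$, put $y' = y+v/k$ with $0 \leq v \leq 1/\eta$. By
  (a), the integrand in~\eqref{eq:ode} is then
  $(1+o(1))e^{(\theta-s)v}\varphi[1](y) \geq \varphi[1](y)/3$. Hence
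  $0 < r(y) \leq 3\eta$. As $\eta$ is arbitrary, the claim follows.
  Finally, with
  $\tilde K(\tau) = (K(\tau)-K(\theta))/(\tau-\theta)$,
  \[
    I_\theta[K] = K(\theta)I_\theta[1]
    + e^{-kq(\theta)}\varphi[\tilde K]
    = \bigl(K(\theta) + (\tilde K(s)+o(1))\,r(y)\bigr)I_\theta[1].
  \]
  This proves (c).

  (d) On $\gamma_{\tau_1}$ we have $\Phi \leq 0$, with equality only at
  $\tau_1$, where $h(\tau_1y) \geq h(\tau_1y_2) > 0$. Also $\re\tau$ is
  bounded below on this path. By compactness and the linear growth of
  $h$, there is a $\delta_0 > 0$ with
  $\Phi(\tau) - h(y\re\tau) \leq -2\delta_0y$ for all $y \geq y_2$ and
  $\tau \in \gamma_{\tau_1}$. Insert this into~\eqref{eq:phase}. The
  factor $C(1+y)^2$ is at most $e^{\delta_0ky}$ for large $k$.
\end{proof}

\subsection{Counting at large distances}

To use Lemma~\ref{lem:saddle}(d) we must bound the growth of $\mu$ and
$\mu^*$ in terms of the energy. Define the decreasing function
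\[
  w(y) =
  \begin{cases}
    e^{k\psi(y)} & \text{if } 0 \leq y \leq y_1, \\
    (ey)^{-k} & \text{if } y_1 < y \leq y_2, \\
    (ey)^{-k}e^{-\delta_0ky} & \text{if } y > y_2,
  \end{cases}
\]
and put
\[
  V = \sup_{r \geq y_1}\,(er)^{-k}\mu([0,r]), \qquad
  V^* = \sup_{r \geq y_1}\,(er)^{-k}\mu^*([0,r]).
\]
Both are finite, because
$\mu([0,r]) \leq e^k\Theta(1/r) = (er)^k\Theta^*(r)$ and similarly for
$\mu^*$. Integration by parts gives
\begin{equation}
  \label{eq:tails}
  \int_{(y_1,y_2]} w\, d\mu \leq CkV, \qquad
  \lambda^{-k}\int_{y > \lambda y_2} w(y/\lambda)\, d\mu
  \leq e^{-\delta k}V \quad (\lambda \geq 1),
\end{equation}
and the same holds for $\mu^*$ and $V^*$.

\begin{lemma}
  \label{lem:counting}
  Every Poisson pair satisfies
  $V + V^* \leq k^4\int_{[0,y_2]} w\, d\mu$.
\end{lemma}

\begin{proof}
  Let $\varphi = \varphi[1/\tau]$. By Lemma~\ref{lem:saddle}(a), (d)
  and by~\eqref{eq:legendre} with $u = \tau_1$, we have
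  $|\varphi| \leq w$ everywhere, $\varphi \geq w/k$ on $[0,y_1]$, and
  $\varphi \geq 0$ on $[y_1,y_2]$. Using~\eqref{eq:poisson},
  Proposition~\ref{prop:weight}(a) and the substitution
  $\tau \mapsto 1/\tau$, we get
  \[
    \lambda^{-k}\int\varphi(y/\lambda)\, d\mu
    = \int\varphi(\lambda y)\, d\mu^*.
  \]
  Write $W = \int w\,d\mu$ and $W^* = \int w\,d\mu^*$. For
  $\lambda \geq 1$ the right hand side is at most $W^*$, since $w$
  decreases. So~\eqref{eq:tails} gives
  \begin{equation}
    \label{eq:core}
    \lambda^{-k}\int_{[0,\lambda y_1]} w(y/\lambda)\, d\mu
    \leq k\,(W^* + e^{-\delta k}V).
  \end{equation}
  The left hand side is at least
  $(e\lambda y_1)^{-k}\mu([0,\lambda y_1])$. Taking the supremum over
  $\lambda \geq 1$ and using $V < \infty$, we obtain $V \leq 2kW^*$.
  Then~\eqref{eq:core} for $\lambda = 1$ and~\eqref{eq:tails} give
  $W \leq Ck^2W^*$. By symmetry, $V^* \leq 2kW$ and $W^* \leq Ck^2W$.
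  Hence $V+V^* \leq Ck^3W$. Finally,
  $W \leq \int_{[0,y_2]}w\,d\mu + e^{-\delta k}V$, and the last term is
  at most $W/2$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:splitting}}

Put $a = I_t[1]$ and $a^* = I_{1/t}[1/(t\tau)]$. By
Lemma~\ref{lem:saddle}(c) both are positive on $[0,y_2]$, and $a^*$
lies between two positive constant multiples of $I_{1/t}[1]$.
Lemma~\ref{lem:saddle}(b) gives~\eqref{eq:small} for any fixed $y_0$
with $0 < y_0 < q'(1/t)$.

\subsubsection{The error terms}

We have $w(y) \leq e^{k(q(t)-ty)}$ on $[0,y_2]$. On $[0,y_1]$ this
is~\eqref{eq:legendre}. It extends to $[y_1,y_2]$ because
$ty - \log(ey)$ decreases for $y \leq 1/t$. Since $w(0) = 1$,
Lemma~\ref{lem:counting} and~\eqref{eq:values} give
\[
  e^{-kq(t)}(V+V^*) \leq k^4(e^{-kq(t)}+E) \leq k^4(t^{-k}+E).
\]
Note that $t^{-k}e^{-kq(1/t)} = e^{-kq(t)}$. So by
Lemma~\ref{lem:saddle}(d) and~\eqref{eq:tails}, the range $y > y_2$
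contributes $O(\err)$ to each term on the right
of~\eqref{eq:identity}.

Next we remove the mass $[0]$ from $\mu$. On the left
of~\eqref{eq:identity} it contributes $K_j(t,0)$. By~\eqref{eq:away}
and~\eqref{eq:values}, on the right it contributes
$K_j(t,0) + O(e^{-kq(t)}) = K_j(t,0)+O(\err)$. Writing $D_0 = E$, we
arrive at
\begin{equation}
  \label{eq:truncated}
  D_j = \int_{[0,y_2]} I_t[K_j]\, d\mu_0
  + t^{-k}\int_{[0,y_2]} I_{1/t}\bigl[K_j^*/(t\tau)\bigr]\, d\mu^*
  + O(\err).
\end{equation}
The case $j = 0$ is~\eqref{eq:E}.

\subsubsection{The signs}

We claim that on $[0,y_2]$
\begin{align}
  \label{eq:primal}
  I_t[K_1] &\leq -ca + Ce^{-\delta k}e^{-kty}, &
  I_t[K_2] &\leq -cya + Ce^{-\delta k}e^{-kty}, \\
  \label{eq:dual}
  I_{1/t}\bigl[K_1^*/(t\tau)\bigr] &\leq -cya^*, &
  I_{1/t}\bigl[K_2^*/(t\tau)\bigr] &\leq (-cy + Ce^{-\delta k})a^*.
\end{align}
Fix a sufficiently small $\eta > 0$, depending only on $t$.

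We begin with~\eqref{eq:primal}. For $s \leq t-\eta$ we have
$ty \leq \zeta(t) < 1$. Thus $K_1(t,y) \leq -c$ and
$K_2(t,y) \leq -cy$, and Lemma~\ref{lem:saddle}(b) applies. For
$|s-t| \leq \eta$ we have $K_j(\max(s,t),y) \leq -c$ for $j = 1,2$,
because $0 < \zeta(t) < 1$ and $\eta$ is small. Here
Lemma~\ref{lem:saddle}(c) applies. For $s \geq t+\eta$, both $a$ and
$I_t[K_j]$ are $O(e^{-\delta k}e^{-kty})$ by
Lemma~\ref{lem:saddle}(b).

The first inequality in~\eqref{eq:dual} holds because
$K_1^*/(t\tau) = -y/t$ does not depend on $\tau$. For the second, put
$\theta = 1/t$. If $s \leq \theta$, then
$\theta y \leq \zeta(\theta) < 1$ and so
$K_2^*(\theta,y) \leq -cy$. This settles the range
$s \leq \theta-\eta$ by Lemma~\ref{lem:saddle}(b). In the range
$s \geq \theta-\eta$ we have $K_2^*(\max(s,\theta),y) \leq -c$. For
$s \leq \theta$ this holds because $y$ is now bounded away from $0$,
and for $s \geq \theta$ it follows from~\eqref{eq:tau2}. So
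Lemma~\ref{lem:saddle}(c) applies.

Inserting~\eqref{eq:primal} and~\eqref{eq:dual}
into~\eqref{eq:truncated} gives~\eqref{eq:D1} and~\eqref{eq:D2}. Here
we use that $e^{-\delta k}\int d\nu^* = O(\err)$
by~\eqref{eq:E}. \qed

\section{Concrete results}
\label{sec:Results}

We now fix $\delta$ as in Theorem~\ref{thm:splitting} and put
$\kappa = \delta/8$, so that $e^{-\kappa n} = e^{-\delta k/4}$. For the
pair~\eqref{eq:pair}, the estimate~\eqref{eq:small} shows that
$\nu^*(\{0\}) = (1+O(e^{-\delta k}))M$. So~\eqref{eq:E} becomes
\begin{equation}
  \label{eq:excess}
  E - M = \int d\nu + \int_{y>0} d\nu^*
  + O\bigl(e^{-\delta k}(E+M+t^{-k})\bigr).
\end{equation}
We also note that
\begin{equation}
  \label{eq:absorb}
  E \geq M+R \quad\text{implies}\quad
  e^{-\delta k}(E+M+t^{-k}) \leq 3e^{-3\delta k/4}(E-M).
\end{equation}

\subsection{Ground states}

\begin{proof}[Proof of Theorem~\ref{thm:ground}]
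  For particles on a torus,~\eqref{eq:excess} gives
  $E \geq M - Ce^{-\delta k}(E+M+t^{-k})$, and hence $E \geq M-R$.

  For a general $X$ we may assume that the energy $E$ is finite. Take
  the Poisson pairs $(\mu_r,\mu_r^*)$ of the finite sets $X_r$, along a
  sequence $r \to \infty$ for which their energies tend to $E$. Here
  $k$ is fixed. For $\beta > 0$, the Cauchy--Schwarz inequality for the
  function $z \mapsto \sum_{x \in X_r}e^{-2\beta\|z-x\|^2}$ on the ball
  $B_{r+\sqrt r}$ gives
  \[
    \liminf_{r \to \infty} \frac{1}{|X_r|}\sum_{x,x' \in X_r}
    e^{-\beta\|x-x'\|^2} \geq \rho\,(\pi/\beta)^k.
  \]
  By~\eqref{eq:poisson} this says that
  $\liminf\Theta_r^*(u) \geq t^kM$ for every $u > 0$. For $u > 1/t$ and
  $b > 0$ we have
  \[
    \Theta_r^*(u) \leq \mu_r^*([0,b]) + e^{-kb(u-1/t)}\Theta_r^*(1/t),
  \]
  and $\Theta_r^*(1/t) \to t^k(1+E)$. Letting $u \to \infty$ we get
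  $\liminf\mu_r^*([0,b]) \geq t^kM$ for every $b > 0$. Since $a^*$ is
  continuous, $\liminf\int d\nu_r^* \geq a^*(0)M$. Now~\eqref{eq:E}
  gives the same lower bound as before.
\end{proof}

\subsection{Critical lattices}

\begin{proof}[Proof of Theorem~\ref{thm:lattices}]
  On each line through the origin, a lattice has at least as many
  points with norm in $(r,2r]$ as with norm in $(0,r]$. Hence
  $\mu((0,1/k]) \leq \mu((1/k,4/k])$. The same holds for $\mu^*$, which
  is a multiple of the counting measure of $L^*$. By~\eqref{eq:small},
  $a$ and $a^*$ lie between two positive constants on $[0,4/k]$.
  Therefore
  \begin{equation}
    \label{eq:doubling}
    \int y\, d\nu \geq \frac{c}{k}\int d\nu \quad\text{and}\quad
    \int y\, d\nu^* \geq \frac{c}{k}\int_{y>0} d\nu^*.
  \end{equation}
  Suppose that $E \geq M+R$. Combining~\eqref{eq:D2},
  \eqref{eq:excess}, \eqref{eq:absorb} and~\eqref{eq:doubling} gives
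  $D_2 \leq -c(E-M)/k$. By Lemma~\ref{lem:trace}(a) the Hessian has
  trace at most $-cn(E-M)$.

  Moreover $D_1 \leq C\,\err \leq E$ by~\eqref{eq:D1}
  and~\eqref{eq:absorb}. If $L$ is critical, then every eigenvalue is
  at least $-E/2$ by Lemma~\ref{lem:trace}(a). So there are at least
  $cn(E-M)/E$ negative eigenvalues.
\end{proof}

By Mahler's compactness criterion, every connected component of an open
sublevel set of the energy contains a local minimum. So, for
$\alpha < \pi^2/2$ and large $n$, no energy barrier separates any
lattice from the lattices of nearly optimal energy.

The next corollary contrasts with the local minima with roots found in
\cite{HMTVZ}.

\begin{corollary}
  There is an absolute constant $c > 0$ such that for large $n$ the
  following holds for every lattice $L$ of density $1$ which is a local
  minimum for $f_\alpha$. If $\alpha \geq \pi$, then
  $\alpha\lambda_1(L)^2 \geq cn$. If $\alpha \leq \pi$, then
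  $\pi^2\lambda_1(L^*)^2/\alpha \geq cn$. In particular, an even
  unimodular lattice with roots is not a local minimum for any
  $\alpha$ with $2\pi^2/(cn) < \alpha < cn/2$.
\end{corollary}

\begin{proof}
  Take $t = 3/2$ and $\alpha \geq \pi$. Then $M \leq 1$ and
  $E \leq M+R \leq 3$. Since $D_2 \geq 0$, \eqref{eq:D2}
  and~\eqref{eq:doubling} give $\int d\nu \leq Cke^{-\delta k}$.
  By~\eqref{eq:small}, every point in the support of $\mu_0$ then
  satisfies $y \geq \min(y_0,\delta/(2t))$. This is the first claim.
  The second follows from
  \[
    1+\Ecal(f_\alpha,L) = (\pi/\alpha)^k
    \bigl(1+\Ecal(f_{\pi^2/\alpha},L^*)\bigr),
  \]
  which shows that $L^*$ is a local minimum for $f_{\pi^2/\alpha}$.
\end{proof}

\subsection{Particles in a box}

\begin{proof}[Proof of Theorem~\ref{thm:particles}]
  The lower bound was shown in the proof of Theorem~\ref{thm:ground}.
  At a local minimum $D_1 \geq 0$ by Lemma~\ref{lem:trace}(b).
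  So~\eqref{eq:D1} gives $\int d\nu + \int y\,d\nu^* \leq C\,\err$. By
  the assumption on $\Lambda^*$, every nonzero point in the support of
  $\mu^*$ satisfies $y \geq e^{-\delta k/4}/k$. Hence
  \[
    \int d\nu + \int_{y>0} d\nu^* \leq Cke^{\delta k/4}\,\err.
  \]
  If $E \geq M+R$, then~\eqref{eq:excess} and~\eqref{eq:absorb} give
  $E-M \leq Cke^{-\delta k/2}(E-M)$, which is impossible for large $k$.
\end{proof}

\subsection{Sphere packings and the threshold}
\label{ssec:packings}

\begin{corollary}
  \label{cor:packing}
  In a periodic configuration in $\R^n$ with minimal distance $d$, the
  average number of points within distance $rd$ of a point is at most
  $(2e/\pi+o(1))^{n/2}r^n$, uniformly for $r \geq 1$. In particular,
  the kissing number of every lattice in $\R^n$ is at most
  $2^{(0.3956+o(1))n}$.
\end{corollary}

\begin{proof}
  Take $\alpha = k/d^2$ in~\eqref{eq:pair}. Then $\mu_0$ is supported
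  on $[1/t,\infty)$, and $1/t > y_2$. So Lemma~\ref{lem:counting} gives
  $\mu([0,r^2/t]) \leq k^4(e/t)^kr^n$. Now let $t$ tend to $\pi/2$.
\end{proof}

For comparison, the kissing number bound of Kabatiansky and Levenshtein
\cite{KL} is $2^{(0.401+o(1))n}$. Letting $r \to \infty$ in
Corollary~\ref{cor:packing} recovers the packing density bound
$(e/(2\pi)+o(1))^{n/2}$ of \cite{OpenAI}. At density $1$ it reads
$d^2 \leq (1+o(1))n/\pi^2$.

Suppose now that for some fixed $\alpha = v\pi^2/2$ with $v > 1$, every
configuration of density $1$ had energy at least
$e^{-o(n)}(\pi/\alpha)^{n/2}$. Take a periodic configuration of density
$1$ with minimal distance $d$ and $\alpha d^2 \geq k$. By
Corollary~\ref{cor:packing} and integration by parts, its energy is at
most $(2e/\pi+o(1))^ke^{-\alpha d^2}$. Comparing the two bounds gives
\[
  d^2 \leq \Bigl(\frac{1+\log v}{v}+o(1)\Bigr)\frac{n}{\pi^2},
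\]
and this also holds if $\alpha d^2 < k$. Since $1+\log v < v$, it would
be an exponential improvement of the packing bound. According to
\cite{OpenAI}, the linear programming bound cannot give such an
improvement.

\end{document}
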